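\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Xb}{\overline{X}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[The values of the $u$-invariant in characteristic $2$]{Singular quadrics and the values of the $u$-invariant in characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

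\begin{abstract}
We study the largest dimension of an anisotropic quadratic form over a field of characteristic $2$, singular forms being allowed. We show that every integer $m\geq 2$ not of the form $2^k-1$ or $2^k-3$ occurs as this dimension, and in particular that every positive even integer does. This determines the possible values, apart from the numbers $2^k-3$ with $k\geq 4$. The main tool is a descent theorem for algebraic cycles over the function field of an arbitrary anisotropic quadric.
\end{abstract}

\maketitle

\section{Introduction}

The $u$-invariant $u(F)$ of a field $F$ records how large the dimension of an anisotropic quadratic form over $F$ can be. Kaplansky asked in \cite{Kap} whether its finite values are all powers of $2$. In characteristic different from $2$, Merkurjev \cite{Mer} realised every positive even integer, Izhboldin \cite{Izh} the value $9$ and Vishik \cite{Vis3} the values $2^k+1$ for $k\geq 3$. Very recently all positive integers not of the form $2^k-1$ or $2^k-3$ have been realised in that setting. We understand this to be due to Karpenko; see \cite[Corollary 8]{GS} for an application.

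In characteristic $2$ a singular form can be anisotropic, and there are two invariants to consider (see \cite{Baeza}). As in \cite{Dol}, we write $u(F)$ for the invariant defined by all quadratic forms and $\widetilde u(F)$ for the one defined by nonsingular forms. The problem of prescribing them was taken up by Mammone, Tignol and Wadsworth in \cite{MTW}. They showed that $\widetilde u(F)$ can be any even number and constructed a field with $u(F)=6$. To our knowledge, the only finite values of $u(F)$ previously known to occur in characteristic $2$ are $2^k$ and $3\cdot 2^{k+1}$ for $k\geq 0$.

There is a reason for this gap. Merkurjev's method protects a form of dimension $m$ by means of a division algebra of exponent $2$ and degree $2^{m/2-1}$. In characteristic $2$ the degree of such an algebra is at most $[F:F^2]$, which is at most $u(F)$. Thus the method cannot give $u(F)=m$ for any $m>8$. Vishik's method uses algebraic cycles instead. It rests on the fact, proved in \cite{Vis2}, that a cycle of small codimension which is defined over the function field of a large smooth quadric is already defined over the base field. To bound $u(F)$ in characteristic $2$, however, one must also pass to function fields of singular quadrics, some of which have no smooth point at all.

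Here we show that every integer $m\geq 2$ not of the form $2^k-1$ or $2^k-3$ is the $u$-invariant of a field of characteristic $2$ (\cref{main}). The values $5$ and $2^k-1$ for $k\geq 2$ are impossible. The problem is therefore settled for all even numbers, and for all odd numbers except $2^k-3$ with $k\geq 4$. We do not decide these last values.

Our starting point is an idea used in \cite{Dol} to bound the $u$-invariants of division algebras. The totally singular part of a form is governed by linear algebra over $F^2$, so it stays anisotropic over a separable extension that splits everything else. For us this means that over the separable closure, where Grassmannians become cellular, cycles of small codimension on the quadric still have even degree. We can then divide a relation between Steenrod operations by $2$. For smooth quadrics in characteristic different from $2$ this division is Karpenko's approach \cite{Kar} to Vishik's theorem. The operations we use are due to Primozic \cite{Pri}. The use of orthogonal Grassmannians to detect anisotropy, including the plan of the odd case, goes back to \cite{Vis1,Vis3}. We have not seen the proof of the recent result mentioned above, and \cref{odd} may have points in common with it.

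After preliminaries in Sections \ref{forms} and \ref{chow}, we replace a singular quadric by a smooth variety in \cref{halving} and carry out the division by $2$. In \cref{funfields} we prove the descent theorem, which suffices for the even values. The odd values need a finer argument, given in \cref{odd}. The fields are constructed in \cref{values}.

\section{Quadratic forms}\label{forms}

All fields have characteristic $2$, and $F_s$ denotes a separable closure of the field $F$. Our general reference for quadratic forms and Chow groups is \cite{EKM}.

We write $[a,b]$ for the form $ax^2+xy+by^2$, $\HH$ for $[0,0]$ and $\qf{a_1,\ldots,a_s}$ for the \emph{totally singular} form $\sum a_ix_i^2$. Any quadratic form is the orthogonal sum of a nonsingular form of some dimension $2r$ and a totally singular form of some dimension $s$. Following \cite{Dol}, we then say that it is \emph{of type $(2r,s)$}.

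The form $\qf{a_1,\ldots,a_s}$ is anisotropic exactly when the $a_i$ are linearly independent over $F^2$. Separable extensions preserve this independence, and nonsingular forms are hyperbolic over $F_s$. This gives the following (cf.~\cite[\S2 and \S4]{Dol}).

\begin{lemma}\label{sep}
The supremum of the dimensions of anisotropic totally singular forms over $F$ is $[F:F^2]$. If $\psi$ is anisotropic of type $(2r,s)$, then $\psi_{F_s}\simeq r\times\HH\perp\psi_0$ with $\psi_0$ anisotropic and totally singular.
\end{lemma}

A form of type $(2r,s)$ has a totally singular subform of dimension $r+s$. Hence $[F:F^2]\leq u(F)\leq 2[F:F^2]$. The next result is not new (see \cite{MMW,MTW}), and we prove it for completeness.

\begin{prop}\label{excluded}
We have $u(F)\neq 5$ and $u(F)\neq 2^k-1$ for all $k\geq 2$.
\end{prop}
\begin{proof}
We may assume that $B=[F:F^2]$ is finite. Suppose that $\psi$ is anisotropic of type $(2r,s)$ with $r\geq 1$ and $r+s=B$. We claim that $u(F)=2B$. Choose a totally singular subspace $W$ of dimension $B$ and a vector $v$ not orthogonal to $W$. Then $\psi(W)=F$, and $\psi(W\cap v^\perp)$ is an $F^2$-hyperplane of $F$. All such hyperplanes are multiples of one another, so after scaling $\psi$ this one is spanned by the monomials $t^I\neq 1$ in a $2$-basis of $F$. On $W+Fv$ the form is then $[1,a]\perp\qf{t^I\mid t^I\neq 1}$ for some $a\in F$. This is a subform of dimension $B+1$ of the Pfister form $\perp_I t^I[1,a]$ of dimension $2B$. The Pfister form is therefore anisotropic, as claimed.

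If $u(F)=2^k-1$, then $B=2^{k-1}$ and the claim applies to any anisotropic form of dimension $u(F)$, a contradiction. If $u(F)=5$, then $B=4$, and by the claim an anisotropic $5$-dimensional form $\psi$ has type $(4,1)$. It lies in a $6$-dimensional nonsingular form with trivial Arf invariant, which must be $\HH\perp\gamma$ with $\gamma$ similar to a $2$-fold Pfister form. By Witt's extension theorem $\psi\simeq\gamma\perp\qf{c}$ for some $c$. So $\psi$ is a neighbour of an anisotropic $3$-fold Pfister form, again a contradiction.
\end{proof}

Let $\psi$ be a nonzero form of dimension $d+2$. We denote the associated projective space by $P$, the quadric $\psi=0$ by $Y\subset P$ and the hyperplane class by $h$. If $\psi$ is anisotropic and $d\geq 1$, then $Y_{F_s}$ is integral by \cref{sep}, and we write $F(\psi)$ for the function field of $Y$.

\begin{lemma}\label{even}
Let $\psi=x_1y_1+\ldots+x_ry_r+\psi_0$ with $\psi_0$ anisotropic, and let $Y_i$ be the section $x_1=\ldots=x_i=0$ of $Y$.
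\begin{enumerate}[$(a)$]
\item Every cycle on $Y$ of codimension at most $d-r$ has even degree.
\item For $0\leq i<r$ the variety $Y_i\setminus Y_{i+1}$ is an affine space. If moreover $i+1<r$ or $\dim\psi_0>0$, then $\CH^i(Y)$ is generated by $h^i$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ Extend scalars to $F(t_1,\ldots,t_r)$. On the subspace given by the equations $x_i=t_iy_i$, the form is $\qf{t_1,\ldots,t_r}\perp\psi_0$, which is anisotropic. Intersecting a cycle of dimension at least $r$ with this subspace and with further hyperplanes gives a zero-cycle class of the same degree on an anisotropic quadric. This degree is even by Springer's theorem \cite[(18.5)]{EKM}.

$(b)$ Set $x_{i+1}=1$ and solve for $y_{i+1}$. Under the further hypothesis, $Y_{i+1}$ has pure codimension $i+1$ in $Y$, so the second statement follows from the localisation sequence.
\end{proof}

\section{Chow groups and Grassmannians}\label{chow}

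Varieties are quasi-projective, and $\Ch$ denotes the Chow group modulo $2$. By \cite{Pri}, there are Steenrod operations $S^i:\Ch^c(W)\to\Ch^{c+i}(W)$ for smooth varieties $W$ over a field of characteristic $2$, with the following properties. We set $S^i=0$ for $i<0$.
\begin{enumerate}[(S1)]
\item The sum $S=\sum_i S^i$ is a ring homomorphism that commutes with pull-backs and with separable extensions of the base field.
\item For $x\in\Ch^c(W)$ we have $S^0(x)=x$, $S^c(x)=x^2$ and $S^i(x)=0$ for $i>c$.
\end{enumerate}
In particular $S(h)=h+h^2$, and we denote this polynomial by $\tau$. We also use the Wu formula for a smooth divisor $j:W'\to W$ with normal bundle $\mathcal N$:
\begin{equation}\label{wu}
S(j_*x)=j_*\big((1+c_1(\mathcal N))\cdot S(x)\big).
\end{equation}
It follows from (S1) and (S2). Indeed, push $x\times 1$ forward from $W'\times\mathbb A^1$ to the blow-up of $W\times\mathbb A^1$ along $W'\times 0$. By localisation, the image of this class under $S$ is the push-forward of $y\times 1$ for some $y\in\Ch(W')$. Restricting to $W\times 1$ gives $S(j_*x)=j_*y$. Restricting to the exceptional divisor, in which $W'$ is a section, gives $y=(1+c_1(\mathcal N))S(x)$.

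Let $X$ be a smooth projective variety over $F$ such that $\Xb=X_{F_s}$ is cellular. Then $\CH(\Xb)$ is a free abelian group that does not change under further field extensions, and $\CH(W\times\Xb)=\CH(W)\otimes\CH(\Xb)$ for every variety $W$ over $F_s$. We call a class on $\Xb$ \emph{rational over} an extension $L/F$ if it comes from $X_L$, and simply \emph{rational} if $L=F$.

Let $\Phi$ be a nonsingular form of dimension $2n+2\geq 4$ with trivial Arf invariant. Let $X(\Phi)$ be one of the two components of its variety of maximal totally isotropic subspaces, with tautological bundle $\mathcal E$. The variety $X=X(\Phi)$ is cellular over any field over which $\Phi$ is hyperbolic. We use the following facts from \cite{Vis1} and \cite[\S\S85--89]{EKM}.
\begin{enumerate}[(G1)]
\item There are classes $z_i\in\CH^i(\Xb)$ with $c_i(\mathcal E)=\pm2z_i$ for all $i\geq 1$ and $z_i=0$ for $i>n$. The products $z_I=\prod_{i\in I}z_i$ for $I\subseteq\{1,\ldots,n\}$ form a basis of $\CH(\Xb)$.
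\item The ring $\Ch(\Xb)$ is generated by the $z_i$ subject to the relations $z_i^2=z_{2i}$, and $S^l(z_i)=\binom il z_{i+l}$.
\item The classes $z_i\times1+1\times z_i\in\Ch(\Xb\times\Xb)$ are rational.
\item If $\Phi$ is isotropic, then $z_n$ is rational.
\end{enumerate}
The computation of $S^l(z_i)$ in \cite{EKM} uses only formal properties of the operations, including the Wu formula, and so applies to those of \cite{Pri}. We write $|I|=\sum_{i\in I}i$ for the codimension of $z_I$.

We call $\Phi$ \emph{full} if no nonzero element of $\Ch^j(\Xb)$ with $1\leq j\leq n$ is rational. By (G4), full forms are anisotropic.

\begin{lemma}\label{generic}
For every $n\geq1$ there is a full form of dimension $2n+2$ over some field.
\end{lemma}
\begin{proof}
Consider the variety of pairs $(q,U)$, where $q$ is a quadratic form on $\FF_2^{2n+2}$ and $U$ is a subspace of dimension $n+1$ with $q|_U=0$. It is a vector bundle over a Grassmannian, so its Chow ring is generated by the Chern classes of the tautological bundle. Its generic fibre over the space of forms is, as a scheme, $X(\Phi)$, where $\Phi$ is the generic form extended to the quadratic extension that kills its Arf invariant. Hence $\CH(X(\Phi))$ is generated by the $c_i(\mathcal E)$, and $\Phi$ is full by (G1).
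\end{proof}

For odd dimensions we use an auxiliary form. Let $n\geq 2$ and $\varphi=\varphi_0\perp\qf{a}$, where $a\in F^\times$ and $\varphi_0$ is nonsingular of dimension $2n-2$, with Arf invariant represented by $\Delta\in F$. For variables $\alpha$ and $\beta$, set
$$\varphi^+=\varphi_0\perp a[1,\Delta+\beta]\perp\alpha[1,\beta]\,.$$
This is a form of dimension $2n+2$ over $F(\alpha,\beta)$ with trivial Arf invariant, and it contains $\varphi$. In particular, if $\varphi^+$ is full then $\varphi$ is anisotropic. We regard $\varphi_0$, $a$ and $\Delta$ as fixed when extending scalars.

\begin{lemma}\label{plus}
Let $X=X(\varphi^+)$.
\begin{enumerate}[$(a)$]
\item For any extension $M/F$, every class in $\CH^1(\Xb)$ that is rational over $M(\alpha,\beta)$ is divisible by $2$.
\item For every $n\geq2$ one can choose $F$ and $\varphi$ so that $\varphi^+$ is full.
\end{enumerate}
\end{lemma}
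\begin{proof}
$(a)$ The class $2z_1$ is rational, and $z_1$ is rational only if the Clifford invariant is trivial (see \cite{MT}). The Clifford invariant of $\varphi^+$ is the sum of a class defined over $M(\beta)$ and the quaternion algebra $[\beta,\alpha)$. It has a nontrivial residue at $\alpha=0$.

$(b)$ Take a full form $\Phi$ of dimension $2n+2$ over a field $F$. Write it as the orthogonal sum of $a_i[1,\beta_i]$ for $1\leq i\leq n+1$, with $\sum\beta_i=0$. Let $\varphi_0$ be the sum of the first $n-1$ terms, $a=a_n$ and $\Delta=\beta_1+\ldots+\beta_{n-1}$. Then $X(\varphi^+)$ and $X(\Phi)$ are the generic fibre and the fibre at $(a_{n+1},\beta_{n+1})$ of a smooth projective family over $F[\alpha^{\pm1},\beta]$. A cycle on the generic fibre extends to the family, and its intersection numbers with monomials in the $c_i(\mathcal E)$ are the same on all fibres. By (G1) these numbers determine its class in $\CH(\Xb)$. So every class that is rational for $\varphi^+$ is rational for $\Phi$.
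\end{proof}

\section{Halving cycles on singular quadrics}\label{halving}

Let $\psi$, $P$ and $Y$ be as in \cref{forms}. Since $Y$ need not be smooth, we transfer its cycles to a smooth variety by a device similar to Jouanolou's \cite{Jou}. Let $T$ be the hypersurface
$$t^2+t=v\psi$$
in the total space of $\mathcal O\oplus\mathcal O(-2)$ over $P$, with fibre coordinates $t$ and $v$. It is smooth over $P$. The preimage of $Y$ in $T$ is the disjoint union of the divisors $Z_0$ and $Z_1$ on which $t=0$ and $t=1$ respectively. Each of them is a line bundle over $Y$. The open set $T\setminus Z_1$ is isomorphic to the total space of $\mathcal O(-2)$, the fibre coordinate being $t/\psi=v/(1+t)$. By the symmetry $t\mapsto t+1$, so is $T\setminus Z_0$.

Let $X$ be a smooth projective variety. Pulling back along the sections $(t,v)=(0,0)$ and $(1,0)$ gives ring homomorphisms
$$\rho_0,\rho_1:\CH(T\times X)\to\CH(P\times X)=\CH(X)[h]/(h^{d+2})\,.$$
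Both are left inverse to the pull-back from $P\times X$. By homotopy invariance, they are the restrictions to the complements of $Z_1\times X$ and $Z_0\times X$ respectively. Let $N(X)$ be the kernel of $\rho_0$, and $N^c(X)$ its part of codimension $c+1$. As $N(X)$ is a direct summand, $\Nb(X)=N(X)/2N(X)$ is the kernel of $\rho_0$ on $\Ch(T\times X)$. It is stable under $S$. We omit $X$ from the notation when it is a point.

\begin{lemma}\label{model}
Pulling back to $Z_1\times X$ and pushing forward defines a surjection $\theta:\CH^c(Y\times X)\to N^c(X)$, and $\rho_1\circ\theta$ is the push-forward to $P\times X$. For $x\in N(X)$ we have $x^2=x\cdot\rho_1(x)$.
\end{lemma}
\begin{proof}
Surjectivity is the localisation sequence. The second statement holds since $Z_1$ is the preimage of $Y$ in the line bundle $T\setminus Z_0$. The class $x-\rho_1(x)$ lies in the kernel of $\rho_1$ and so is supported on $Z_0\times X$, which is disjoint from $Z_1\times X$. Its product with $x$ is therefore zero.
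\end{proof}

Now fix a separable extension $E/F$ such that $X_E$ is cellular. Write $\psi_E\simeq r\times\HH\perp\psi_0$ with $\psi_0$ anisotropic, and set
$$b=d-r\quad\textrm{and}\quad R=\FF_2[h]/(h^{b+2})\,.$$
Let $a\in N^i$ be a class over $E$. If $i\leq b$, then $\rho_1(a)=2mh^{i+1}$ with $m\in\ZZ$ by \cref{even}, and we set $D(a)=mh^{i+1}\in R$. If $i>b$ we set $D(a)=0$. This defines an $\FF_2[h]$-linear map $D:\Nb\to R$ over $E$.

For example, $[Z_1]^2=2h[Z_1]$ by \cref{model}. Hence $S[Z_1]=[Z_1]$ and
\begin{equation}\label{standard}
D\big(S(h^i[Z_1])\big)=h\tau^i\quad\textrm{for all } i\geq0\,.
\end{equation}

Choose a homogeneous basis $(e_\mu)$ of $\Ch(X_E)$, and let $|e_\mu|$ be the codimension of $e_\mu$. For $x\in\Nb^c(X)$ we can write $x_E=\sum_\mu a_\mu\times e_\mu$ with $a_\mu\in\Nb^{c-|e_\mu|}$.

\begin{prop}\label{key}
Let $x\in\Nb^c(X)$ be defined over $F$ and let $1\leq J\leq c+1$. Let $\lambda:R\to\FF_2$ be a linear map such that $\lambda(\tau^{c+1-J+l})=0$ for all integers $l$ with $0\leq l<J/2$. Then the class
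$$\sum_\mu\lambda\big(D(Sa_\mu)\big)\,S^{J-|e_\mu|}(e_\mu)\in\Ch^J(X_E)$$
is rational.
\end{prop}
\begin{proof}
Define $\Lambda:\CH(P\times X)\to\CH^J(X)$ by adding up the codimension $J$ parts of the coefficients of those $h^p$ for which $\lambda(h^p)=1$. Lift $x$ to $N^c(X)$, and write the image of the lift under $\rho_1$ as $\sum_ph^p\times w_{c+1-p}$ with $w_j\in\CH^j(X)$. Let $\sigma\in N(X)$ be a lift of $S(x)$. As $\rho_1$ commutes with $S$, we have
$$\Lambda(\rho_1\sigma)\equiv\sum_l\lambda(\tau^{c+1-J+l})\,S^l(w_{J-l})\pmod 2\,.$$
The terms with $l<J/2$ vanish by hypothesis, and those with $l>J/2$ by (S2). If $J$ is even, there remains $\lambda(\tau^p)w^2$, where $w=w_{J/2}$ and $p=c+1-J/2$. If $\lambda(\tau^p)\neq0$, then $p\leq b+1$, so $w_E$ is divisible by $2$. In all cases we obtain
$$\Lambda(\rho_1\sigma)=2\gamma+\gamma'\quad\textrm{with }\gamma,\gamma'\in\CH^J(X)\textrm{ and }\gamma'_E\in4\CH^J(X_E)\,.$$
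On the other hand $S(x_E)=\sum_\mu S(a_\mu)\times S(e_\mu)$. By the definition of $D$, the class $\Lambda(\rho_1\sigma)_E$ is twice a lift of the class in the statement. As $\CH(X_E)$ is torsion-free, that class is $\gamma_E$ modulo $2$.
\end{proof}

\section{Function fields of quadrics}\label{funfields}

We now prove the descent theorem. For $s\leq1$ the quadric is smooth, and the bound is the one found by Vishik \cite{Vis2} in characteristic different from $2$.

\begin{theorem}\label{descent}
Let $X$ be a smooth projective variety over $F$ that is cellular over $F_s$. Let $\psi$ be an anisotropic form over $F$ of type $(2r,s)$ and of dimension at least $3$, and let $c\geq1$. Assume one of the following.
\begin{enumerate}[$(1)$]
\item $r\geq1$ and $c\leq r+s-2$.
\item $r=0$ and $2c\leq s-1$.
\end{enumerate}
Then every class $y\in\Ch^c(\Xb)$ that is rational over $F(\psi)$ is rational over $F$.
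\end{theorem}
\begin{proof}
We take $E=F_s$ in \cref{halving}. By \cref{sep} the two meanings of $r$ agree, and $b=r+s-2$. Choose $\xi\in\Ch^c(Y\times X)$ whose restriction to $X_{F(\psi)}$ gives $y$. Write $\xi_E=\sum_\mu\xi_\mu\times e_\mu$, and set $x=\theta(\xi)$ and $a_\mu=\theta(\xi_\mu)$. Let $i_\mu=c-|e_\mu|$ be the codimension of $\xi_\mu$. If $i_\mu=0$, then $\xi_\mu=m_\mu[Y]$ with $m_\mu\in\FF_2$, and $D(Sa_\mu)=m_\mu h$ by \eqref{standard}. Moreover $y=\sum_{i_\mu=0}m_\mu e_\mu$.

$(1)$ Here $c+1\leq b+1$. Let $\lambda(h^p)=1$ for $p\leq c+1$ and $\lambda(h^p)=0$ otherwise. On polynomials of degree at most $c+1$ this is evaluation at $h=1$. For $0\leq l<c/2$ the polynomial $\tau^{1+l}$ has degree at most $c+1$ and vanishes at $1$. So \cref{key} with $J=c$ shows that
$$y+\sum_{i_\mu>0}\lambda\big(D(Sa_\mu)\big)S^{i_\mu}(e_\mu)$$
is rational. By (S2) only terms with $2i_\mu\leq c$ can contribute. We show that these vanish too.

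Fix such a $\mu$ and let $i=i_\mu$. Let $T'$ be the preimage in $T_E$ of the hyperplane $x_1=0$, with inclusion $j$. It is the variety constructed in \cref{halving} for the restriction of $\psi_E$ to this hyperplane. As $Y_E\setminus Y_1$ is an affine space and $i>0$, the class $\xi_\mu$ comes from a class $\xi'$ on $Y_1$. Hence $a_\mu=j_*(a')$ with $a'=\theta(\xi')\in\Ch^i(T')$. The degree of $\xi'$ is even by \cref{even}, so $S^i(a')=a'\cdot\rho_1(a')=0$ by \cref{model}. Thus $j_*S(a')$ has no component of codimension greater than $2i$, and $g=D(j_*S(a'))$ is a polynomial of degree at most $2i\leq c$. By \eqref{wu} we have $D(Sa_\mu)=(1+h)g$, on which $\lambda$ vanishes.

$(2)$ Here $b=d$ and $2c\leq b+1$. Let $\lambda(h^p)=1$ for all $p\leq b+1$, and for $0\leq i\leq c$ set
$$y^{(i)}=\sum_{i_\mu=i}\lambda\big(D(Sa_\mu)\big)e_\mu\in\Ch^{c-i}(\Xb)\,.$$
Then $y^{(0)}=y$. Let $i<c$ and $J=c-i$. For $0\leq l<J/2$ the polynomial $\tau^{i+1+l}$ has degree at most $c+i+1\leq b+1$, so $\lambda$ vanishes on it. By \cref{key} the class
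$$y^{(i)}+\sum_{k\geq1}S^k\big(y^{(i+k)}\big)$$
is rational. The class $y^{(c)}\in\Ch^0(\Xb)$ is rational, and $S$ preserves rationality. By descending induction every $y^{(i)}$ is rational.
\end{proof}

\begin{cor}\label{fulleven}
Let $\Phi$ be a full form of dimension $2n+2$ and let $\psi$ be an anisotropic form of type $(2r,s)$. Then $\Phi_{F(\psi)}$ is full in each of the following cases.
\begin{enumerate}[$(a)$]
\item $\dim\psi=2n+3$.
\item $r=0$ and $\dim\psi=2n+1$.
\item $r\geq1$, $s\geq4$ and $\dim\psi=2n$.
\end{enumerate}
\end{cor}
\begin{proof}
In each case \cref{descent} applies to all $c\leq n$. Indeed, if $r=0$ then $s-1\geq2n$. If $r\geq1$, then $r+s-2$ equals $n+(s-1)/2$ with $s\geq1$ in case $(a)$, and $n+s/2-2$ in case $(c)$.
\end{proof}

\section{Odd dimensional forms}\label{odd}

In this section we treat the forms of dimension $2n$ that are left over from \cref{fulleven}. They can destroy fullness in general. For the forms $\varphi^+$ we show that they do not, using that $\psi$ does not involve the variables $\alpha$ and $\beta$.

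Throughout the section, $n$ is a positive integer such that neither $n$ nor $n+1$ is a power of $2$. In particular $n\geq5$. Let $\varphi$ be a form of dimension $2n-1$ over $F$ such that $\varphi^+$ is full. Let $\psi$ be an anisotropic form over $F$ of type $(2n,0)$ or $(2n-2,2)$. We work over $L=F(\alpha,\beta)$, with $X=X(\varphi^+)$ and with $Y$ the quadric of $\psi_L$. There are two cases.
\begin{enumerate}[(A)]
\item The form $\psi$ is singular or has nontrivial Arf invariant. Then there is a separable extension $F'/F$ with $\psi_{F'}\simeq(n-1)\times\HH\perp\psi_0$, where $\psi_0$ is an anisotropic binary form. If $\psi$ is singular we take $F'=F_s$. Otherwise we take a tower of function fields of smooth quadrics of dimension at least $2$, which does not kill the Arf invariant.
\item The form $\psi$ is nonsingular with trivial Arf invariant. We take $F'=F_s$.
\end{enumerate}
Let $E$ be the function field of $X$ over $F'(\alpha,\beta)$. Then $X_E$ is cellular. As $F'$ is algebraically closed in $E$, the form $\psi_0$ in case (A) remains anisotropic. In the notation of \cref{halving}, we have $b=n-1$ in case (A) and $b=n-2$ in case (B).

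For $x\in\Nb^c(X)$ write $x_E=\sum_Ia_I\times z_I$. For $c-b\leq j\leq c$ define $y_j(x)\in\Ch^j(\Xb)$ by
$$\sum_{|I|=j}D(a_I)\otimes z_I=h^{c-j+1}\otimes y_j(x)\,,$$
and set $y_j(x)=0$ for $j>c$. If $x=\theta(\xi)$, then $y_c(x)$ is the class given by the restriction of $\xi$ to $X_{L(\psi)}$. Our aim is therefore to show that $y_c(x)=0$ whenever $1\leq c\leq n$.

\begin{lemma}\label{relation}
Let $x\in\Nb^c(X)$ with $c\leq b+1$. Let $0\leq\nu\leq c$ and $2\nu+2\leq J\leq\min\{c+1,n\}$. Then
$$\sum_{e\geq0}S^{J-\nu-2^e}\big(y_{\nu+2^e}(x)\big)=0\,.$$
\end{lemma}
\begin{proof}
For $a\in\Nb^i$ over $E$ we have $D(Sa)=(1+h)^iD(a)$. For $i\leq n-2$ this follows from \cref{even}$(b)$ and \eqref{standard}. For $i\geq n-1$ we have $i\geq b$, so both sides equal $D(a)$ in $R$. Consequently
$$\sum_ID(Sa_I)\otimes z_I=\sum_jh\tau^{c-j}\otimes y_j(x)\,.$$
The powers $1,\tau,\ldots,\tau^{b+1}$ form a basis of $R$, and $h=\sum_{e\geq0}\tau^{2^e}$. Let $\lambda$ take the coefficient of $\tau^{c-\nu}$. Then $\lambda(h\tau^{c-j})=1$ exactly when $j-\nu$ is a power of $2$. Also $\lambda(\tau^{c+1-J+l})\neq0$ only for $l=J-1-\nu$, which is at least $J/2$. So the sum in the statement is rational by \cref{key}. It is zero as $\varphi^+$ is full.
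\end{proof}

\begin{lemma}\label{derive}
Let $x\in\Nb^c(X)$, and let $j\geq1$ with $c-b\leq j\leq c\leq n$. If $y_j(x)\notin\{0,z_j\}$, then there are $i$ with $0<i<j$ and $x'\in\Nb^{c-i}(X)$ such that $y_{j-i}(x')\neq0$.
\end{lemma}
\begin{proof}
By (G2), the rule $z_i\mapsto z_i\times1+1\times z_i$ defines a ring homomorphism $\delta:\Ch(\Xb)\to\Ch(\Xb\times\Xb)$. Its values are rational by (G3). The push-forward of $\delta(g)$ to the first factor is $\deg(g)\cdot1$, as one sees for reasons of dimension, and by expanding $\delta(g)$ when $g$ is the class of a point. Moreover
$$1\times z_I=\sum_{I'\subseteq I}(z_{I\setminus I'}\times1)\cdot\delta(z_{I'})\,.$$
By hypothesis $y_j(x)$ involves some $z_I$ where $I$ has at least two elements. Choose $i\in I$, and let $g$ be the element dual to $z_i$ in the basis dual to $(z_{I'})$ under the intersection pairing. Pull $x$ back to $T\times X\times X$ along the projection omitting the middle factor, multiply by a class over $L$ that gives $\delta(g)$, and push forward along the projection omitting the last factor. The result is a class $x'\in\Nb^{c-i}(X)$ with
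$$x'_E=\sum_{I'\ni i}a_{I'}\times z_{I'\setminus\{i\}}\,.$$
Then $y_{j-i}(x')$ involves $z_{I\setminus\{i\}}$.
\end{proof}

\begin{lemma}\label{anchor}
Let $x\in\Nb^c(X)$ with $1\leq c\leq b+1$. Then $y_1(x)=0$.
\end{lemma}
\begin{proof}
Let $x$ be the reduction of $\theta(\xi)$ with $\xi\in\CH^c(Y\times X)$. Let $w\in\CH^1(X)$ be the coefficient of $h^c$ in the push-forward of $\xi$ to $P\times X$. We must show that $w_E$ is divisible by $4$.

Extend scalars to $F'(\alpha,\beta)$. By \cref{even}$(b)$ and localisation, $\xi$ is a sum of classes $h^i\times\eta$ with $i\leq n-2$ and of a class supported on $Y_{n-1}\times X$. The push-forward of $h^i\times\eta$ is $2h^{i+1}\times\eta$. It contributes to $w$ only if $\eta\in\CH^1(X)$, and then $2\eta_E$ is divisible by $4$ by \cref{plus}$(a)$.

As $Y_{n-1}$ has codimension $n$ in $P$, the remaining class can contribute only if $c=n$, hence only in case (A). Let $M/F'$ be the quadratic extension defined by $\psi_0$. Then $Y_{n-1}$ is the union of a linear subspace of codimension $n+1$ in $P$ and an affine space of dimension $n-1$ defined over $M(\alpha,\beta)$. The former does not contribute. The latter contributes the norm of a divisor class $\eta$ on $X_{M(\alpha,\beta)}$. In $\CH^1(\Xb)$ this norm equals $2\eta$, which is again divisible by $4$ by \cref{plus}$(a)$.
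\end{proof}

\begin{prop}\label{vanish}
Let $x\in\Nb^c(X)$ with $c\leq b+1$. Then $y_j(x)=0$ for all $j\geq1$.
\end{prop}
\begin{proof}
Suppose not, and among all such $c$ and $x$ choose a counterexample with $j$ minimal. Then $2\leq j\leq c\leq n$ by \cref{anchor}, and $y_j(x)=z_j$ by \cref{derive}. Let $2^e\leq j<2^{e+1}$, so that $e\geq1$.

If $j\leq2^{e+1}-2$, we apply \cref{relation} with $\nu=j-2^e$ and $J=j$. By the minimality of $j$ it reads $y_j(x)=0$, a contradiction.

If $j=2^{e+1}-1$, then $j+1\leq n$, because $n+1$ is not a power of $2$. We apply \cref{relation} with $\nu=2^e-1$ and $J=j+1$. It reads $S^1(z_j)=0$, whereas $S^1(z_j)=z_{j+1}\neq0$ by (G2).
\end{proof}

This leaves only codimension $n$ in case (B). There a cycle of middle dimension on $Y_E$ may have odd degree, and we need a relation that avoids these cycles.

\begin{prop}\label{top}
In case \textup{(B)} we have $y_n(x)=0$ for all $x\in\Nb^n(X)$.
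\end{prop}
\begin{proof}
Let $x=\theta(\xi)$ with $\xi\in\Ch^n(Y\times X)$, and write $y_j=y_j(x)$. The quadric $Y$ is smooth of dimension $2n-2$. By \cref{even}$(b)$ we have
$$\xi_E=\sum_{j=2}^nh^{n-j}\times y_j+\xi_1\times z_1+\xi_0\times1$$
with $\xi_1\in\Ch^{n-1}(Y_E)$ and $\xi_0\in\Ch^n(Y_E)$. By \cref{derive} and \cref{vanish}, we have $y_j\in\{0,z_j\}$ for $2\leq j\leq n$.

We may assume that $\xi_0$ has even degree. Otherwise the restriction of $\xi$ to $Y_{L(X)}$ is a cycle class of dimension $n-2$ and odd degree. By \cref{even}$(a)$ the Witt index of $\psi_{L(X)}$ is then at least $n-1$, so this form is hyperbolic, its Arf invariant being trivial. Lift the class of a maximal linear subspace of $Y_{L(X)}$ to $\xi'\in\Ch^{n-1}(Y\times X)$. Replacing $\xi$ by $\xi+h\xi'$ makes the degree of $\xi_0$ even and does not change $y_n$.

Let $q$ be the largest power of $2$ dividing $n$. Then $n/q$ is odd and at least $3$. By Lucas' theorem $\binom{n-1-q}{q}$ is odd and $\binom{n-q}{q}$ is even. For $f\in\FF_2[h]$, the sum $f(h)+f(h+1)$ is a polynomial in $\tau$. Let $\lambda(f)$ be the sum of the coefficients of $\tau^0$ and $\tau^q$ in it. Then $\lambda(\tau^i)=0$ for all $i\geq 0$, and $\lambda(h\tau^i)=1$ exactly for $i=0$ and $i=q$. The identity
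$$h^p+(h+1)^p=\sum_{0\leq l<p/2}\binom{p-1-l}{l}\tau^l$$
shows that $\lambda(h^n)=0$.

Let $\iota$ be the inclusion of $Y\times X$ in $P\times X$. Its normal bundle is $\mathcal O(2)$, so $\iota_*$ commutes with $S$ by \eqref{wu}. Choose an integral lift $\widetilde\xi$ of $\xi$ and integral lifts $\sigma_i$ of $S^i(\xi)$ for $0\leq i\leq n$, taking $\sigma_n=\widetilde\xi^{\,2}$. For $1\leq p\leq n+1$ let $\gamma_p\in\CH^n(X)$ be the coefficient of $h^p$ in $\iota_*\sigma_{p-1}$. Write $\iota_*\xi=\sum_ph^p\times w_{n+1-p}$ with $w_j\in\Ch^j(X)$. Comparing the parts of $\iota_*S(\xi)$ and $S(\iota_*\xi)$ of codimension $n$ on $X$ gives
$$\sum_{p=1}^{n+1}h^p\times\gamma_p\equiv\sum_{0\leq l\leq n/2}\tau^{1+l}\times S^l(w_{n-l})\pmod2\,.$$
The polynomials here have degree at most $n+2\leq\dim P$, so we may apply $\lambda$. Thus the sum of those $\gamma_p$ with $\lambda(h^p)=1$ equals $2\gamma$ for some $\gamma\in\CH^n(X)$. This sum does not involve $\gamma_n$.

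We compute $\gamma_E$ modulo $2$. Let
$$G=\sum_{j=2}^nh\tau^{n-j}\otimes S^{n-j}(y_j)\in\FF_2[h]\otimes\Ch^n(\Xb)\,.$$
By (S2) only terms with $j\geq n/2$ occur, so $G$ has degree at most $n+1$ in $h$. For $p\leq n-1$ the group $\CH^{p-1}(Y_E)$ is generated by $h^{p-1}$. Hence $(\gamma_p)_E$ is twice a lift of the coefficient of $h^p$ in $G$.

For $p=n+1$ we expand $\widetilde\xi_E^{\,2}$ and take the part in $\CH^n(Y_E)\otimes\CH^n(\Xb)$. The product of the terms indexed by $j$ and $n-j$ occurs twice if $j\neq n/2$. For $j=0$ and for $2\leq j<n/2$ the cycle on $Y_E$ in this product has even degree, so the contribution to $(\gamma_{n+1})_E$ is divisible by $4$. For $j=1$ the contribution is twice a lift of a multiple of $z_1y_{n-1}$. If $n$ is even, $j=n/2$ contributes twice a lift of $y_{n/2}^2$, which is the coefficient of $h^{n+1}$ in $G$. For odd $n$ that coefficient is zero.

Altogether, for some $\varepsilon\in\FF_2$,
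$$\gamma_E\equiv(\lambda\otimes\mathrm{id})(G)+\varepsilon z_1y_{n-1}=y_n+S^q(y_{n-q})+\varepsilon z_1y_{n-1}\pmod2\,.$$
This class is rational, hence zero. By (G2) and the parity of $\binom{n-q}{q}$ we have $S^q(y_{n-q})=0$. As $z_n$ and $z_1z_{n-1}$ are distinct basis elements, $y_n=0$.
\end{proof}

\begin{cor}\label{fullodd}
The form $(\varphi_{F(\psi)})^+$ is full.
\end{cor}
\begin{proof}
This form is $\varphi^+$ extended to $F(\psi)(\alpha,\beta)=L(\psi)$. A class in $\Ch^c(\Xb)$ that is rational over $L(\psi)$ equals $y_c(x)$ for some $x\in\Nb^c(X)$. For $1\leq c\leq n$ it is zero by \cref{vanish} and \cref{top}.
\end{proof}

\section{Values of the $u$-invariant}\label{values}

We can now construct the fields, by the usual iteration of function fields from \cite{Mer}.

\begin{theorem}\label{main}
Let $m\geq2$ be an integer that is not of the form $2^k-1$ or $2^k-3$. Then there is a field $F$ of characteristic $2$ with $u(F)=m$, and for this field $\widetilde u(F)$ is the largest even integer not exceeding $m$.
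\end{theorem}
\begin{proof}
For $m=2$ take a finite field. If $m=2n+2\geq4$, choose a field $F_0$ and a full form $\Phi$ of dimension $m$ over $F_0$ by \cref{generic}. Call an extension $F/F_0$ \emph{admissible} if $\Phi_F$ is full. Call a form \emph{large} if it has dimension $m+1$.

If $m=2n-1$, then neither $n$ nor $n+1$ is a power of $2$. Choose $F_0$ and $\varphi$ of dimension $m$ with $\varphi^+$ full by \cref{plus}$(b)$. Call $F/F_0$ \emph{admissible} if $(\varphi_F)^+$ is full. Call a form \emph{large} if it has dimension $m+1$ and is not totally singular, or if it has dimension $m+2$ and is totally singular.

In both cases, if $F$ is admissible and $\psi$ is an anisotropic large form over $F$, then $F(\psi)$ is admissible. For even $m$ this is \cref{fulleven}$(a)$. For odd $m$ it is \cref{fullodd}, together with \cref{fulleven}$(b)$ and $(c)$ applied over $F(\alpha,\beta)$. The union of a chain of admissible fields is admissible, since any cycle over the union is defined over a member of the chain.

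Given an admissible field $F_i$, well-order the large forms over it. Pass in turn to the function field of each one that is still anisotropic, taking unions at limit ordinals. This gives an admissible field $F_{i+1}$ over which all of them are isotropic. Then $F=\bigcup_iF_i$ is admissible, and every large form over $F$ is isotropic.

By (G4), the form $\Phi_F$ or $\varphi_F$ is anisotropic, so $u(F)\geq m$. For even $m$ we clearly have $u(F)\leq m$. For odd $m$, \cref{sep} gives $[F:F^2]\leq m+1$. As $m+1$ is not a power of $2$, it follows that $[F:F^2]\leq m$. So the totally singular forms of dimension $m+1$ are isotropic as well, and $u(F)\leq m$. Finally, $\Phi_F$ or $(\varphi_0)_F$ is an anisotropic nonsingular form whose dimension is the largest even integer not exceeding $m$.
\end{proof}

Together with \cref{excluded}, this gives the following.

\begin{cor}
Let $m\geq2$ be an integer that is not of the form $2^k-3$ with $k\geq4$. Then $m$ is the $u$-invariant of a field of characteristic $2$ if and only if $m\neq5$ and $m+1$ is not a power of $2$.
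\end{cor}

For $m=2^k-3$ the argument breaks down in the last step of \cref{vanish}, where $z_{j+1}$ would be zero. By \cref{excluded} this cannot be repaired for $k=3$. We do not know what happens for larger $k$.

\begin{question}
Is there a field $F$ of characteristic $2$ with $u(F)=2^k-3$ for some $k\geq4$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Baeza} R.~Baeza, Comparing $u$-invariants of fields of characteristic $2$, \emph{Bol. Soc. Brasil. Mat.} 13 (1982), 105--114.

\bibitem{Dol} A.~Dolphin, Generalised quadratic forms and the $u$-invariant, arXiv preprint, 2016.

\bibitem{EKM} R.~Elman, N.~Karpenko and A.~Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc. Colloq. Publ. 56, 2008.

\bibitem{GS} E.~Ghate and S.~Srimathy, Which numbers are $u$-invariants of perfectoid fields?, arXiv:2608.08052.

\bibitem{Izh} O.~Izhboldin, Fields of $u$-invariant $9$, \emph{Ann. of Math.} 154 (2001), 529--587.

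\bibitem{Jou} J.-P.~Jouanolou, Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique, in \emph{Algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem{Kap} I.~Kaplansky, Quadratic forms, \emph{J. Math. Soc. Japan} 5 (1953), 200--207.

\bibitem{Kar} N.~Karpenko, Variations on a theme of rationality of cycles, \emph{Cent. Eur. J. Math.} 11 (2013).

\bibitem{MMW} P.~Mammone, R.~Moresi and A.~Wadsworth, $u$-invariants of fields of characteristic $2$, \emph{Math. Z.} 208 (1991), 335--347.

\bibitem{MTW} P.~Mammone, J.-P.~Tignol and A.~Wadsworth, Fields of characteristic $2$ with prescribed $u$-invariants, \emph{Math. Ann.} 290 (1991), 109--128.

\bibitem{Mer} A.~Merkurjev, Simple algebras and quadratic forms, \emph{Math. USSR-Izv.} 38 (1992), 215--221.

\bibitem{MT} A.~Merkurjev and J.-P.~Tignol, The multipliers of similitudes and the Brauer group of homogeneous varieties, \emph{J. Reine Angew. Math.} 461 (1995), 13--47.

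\bibitem{Pri} E.~Primozic, Motivic Steenrod operations in characteristic $p$, \emph{Forum Math. Sigma} 8 (2020), e52.

\bibitem{Vis1} A.~Vishik, On the Chow groups of quadratic Grassmannians, \emph{Doc. Math.} 10 (2005), 111--130.

\bibitem{Vis2} A.~Vishik, Generic points of quadrics and Chow groups, \emph{Manuscripta Math.} 122 (2007), 365--374.

\bibitem{Vis3} A.~Vishik, Fields of $u$-invariant $2^r+1$, in \emph{Algebra, arithmetic, and geometry, Vol.~II}, Progr. Math. 270, Birkh\"auser, 2009, 661--685.

\end{thebibliography}

\end{document}
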